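\documentclass[11pt,letterpaper]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\setlist[enumerate]{label=({\roman*})}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\wtM{\widetilde M}
\def\wtX{\widetilde X}
\def\sC{\mathsf C}
\def\sS{\mathsf S}
\def\cP{\mathcal P}
\def\cB{\mathcal B}
\def\cL{\mathcal L}
\def\cY{\mathcal Y}
\def\cT{\mathcal T}
\def\cV{\mathcal V}
\def\cD{\mathcal D}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[A Chebotarev theorem for hyperbolic covers]{A Chebotarev theorem for hyperbolic covers of Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

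\begin{abstract}
We count the periodic orbits of an Anosov flow with a given Frobenius class in a cover whose group is non-elementary and word hyperbolic. If the flow is reversible (for example, a geodesic flow) or the group is virtually free, the count is asymptotic to $ce^{hT}/T^{5/2}$ for a finite class and to $ce^{hT}/T^{3/2}$ for an infinite class, and the orbits equidistribute. We also obtain a positive density Liv\v{s}ic theorem for these covers and a complete asymptotic expansion for symmetric random walks on hyperbolic groups.
\end{abstract}

\maketitle

\section{Introduction}

Let $X^t:M\to M$ be a smooth transitive Anosov flow on a compact manifold. Let $\wtM$ be a regular cover of $M$, with covering group $G$ and lifted flow $\wtX^t$. A prime periodic orbit $\gamma$, of period $\ell(\gamma)$, lifts to paths whose endpoints differ by elements of a single conjugacy class of $G$, called its \emph{Frobenius class}. We write $\cP(\sC)$ for the set of prime periodic orbits with Frobenius class $\sC$, and $\cP_0$ when $\sC$ is the trivial class. For a function $\psi$ on $M$, we write $\int_\gamma\psi$ for its time integral over one period.

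When $G$ is finite, the asymptotic size of $\cP(\sC)$ is given by an analogue of Chebotarev's theorem \cite{PP86}, \cite{Sunada}. When $G=H_1(M,\Z)$ has rank $b$ and the flow is homologically full, the number of orbits in $\cP(\sC)$ with period at most $T$ is asymptotic to $ce^{hT}/T^{1+b/2}$ \cite{Lalley89}, \cite{KS}, \cite{Sharp93}. For amenable groups there is the following equidistribution theorem, whose unweighted case is due to Dougall and Sharp \cite{DS}.

\begin{theorem}[Sharp \cite{Sharp}]\label{th:sharp}
Suppose that $G$ is amenable and $\wtX^t$ is transitive, and let $\varphi:M\to\R$ be H\"older continuous. For large $\Delta$, the orbits in $\cP_0$ with $T<\ell(\gamma)\le T+\Delta$, weighted by $\exp\int_\gamma\varphi$, equidistribute as $T\to\infty$.
\end{theorem}

In \cite{Sharp}, such counting and equidistribution results are used to reprove the abelian Liv\v{s}ic theorem of Gogolev and Rodriguez Hertz \cite{GRH}, and to extend it to sets of positive density and to amenable covers. Pollicott and Sharp \cite{PS} later proved the Liv\v{s}ic theorem for every cover with a transitive lifted flow, by an argument which avoids counting. The counting problem itself changes when $G$ is not amenable: the exponential growth rate of $\cP_0$ is then strictly smaller than in the maximal abelian subcover \cite{DS}, so it cannot be detected by characters. We know of no asymptotic formula or equidistribution theorem for such a cover.

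We prove both for hyperbolic covering groups. Say that $(X,\varphi)$ is \emph{reversible} on $\wtM$ if there is a homeomorphism $\iota$ of $\wtM$ which commutes with $G$, satisfies $\iota\circ\wtX^t=\wtX^{-t}\circ\iota$, and preserves the lift of $\varphi$.

\begin{theorem}\label{th:main}
Suppose that $G$ is a non-elementary word hyperbolic group and that $\wtX^t$ is topologically mixing. Let $\varphi:M\to\R$ be H\"older continuous, and assume that either
\begin{itemize}
\item $(X,\varphi)$ is reversible on $\wtM$, or
\item $G$ is virtually free.
\end{itemize}
Let $h$ be the exponential growth rate of $\cP_0$ weighted by $\exp\int_\gamma\varphi$, and assume $h>0$. Then there is an invariant probability measure $m_\varphi$ on $M$ with the following property. For each conjugacy class $\sC$ there is $c_\sC>0$ such that, for every continuous $\psi:M\to\R$,
\[
\sum_{\substack{\gamma\in\cP(\sC)\\ \ell(\gamma)\le T}} e^{\int_\gamma\varphi}\,\frac{\int_\gamma\psi}{\ell(\gamma)}
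=\left(c_\sC\int\psi\,dm_\varphi+o(1)\right)\frac{e^{hT}}{T^{\kappa}},
\]
where $\kappa=5/2$ if $\sC$ is finite and $\kappa=3/2$ if $\sC$ is infinite.
\end{theorem}

The condition $h>0$ holds for $\varphi=0$, and can always be arranged by adding a constant to $\varphi$.

\begin{remark}
Let $N$ be a compact manifold of negative sectional curvature, and let $G$ be a non-elementary hyperbolic quotient of $\pi_1(N)$ by a non-trivial normal subgroup. The geodesic flow on the corresponding cover is topologically mixing \cite{Eberlein}, and it is reversed by $v\mapsto-v$. So the number of closed geodesics of length at most $T$ which lift to closed geodesics is asymptotic to $ce^{hT}/T^{5/2}$. Each infinite conjugacy class contains more closed geodesics, by a factor of order $T$.
\end{remark}

The proof also extends the positive density theorem of \cite{Sharp} from homology covers to these covers. (For the trivial cover, see Dilsavor and Marshall Reber \cite{DMR}.)

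\begin{theorem}\label{th:livsic}
Assume the hypotheses of Theorem \ref{th:main} with $\varphi=0$. If a H\"older continuous function $f:M\to\R$ satisfies
\[
\limsup_{T\to\infty}\frac{\#\{\gamma\in\cP_0:\ell(\gamma)\le T,\ \int_\gamma f=0\}}{\#\{\gamma\in\cP_0:\ell(\gamma)\le T\}}>0,
\]
then $f=\omega(X)+L_Xu$, where $\omega$ is a smooth closed $1$-form, $u$ is H\"older continuous, and $L_X$ is differentiation along the flow.
\end{theorem}

The closest earlier results concern random walks. The local limit theorem with exponent $3/2$ was proved by Lalley \cite{Lalley93} for free groups, by Gou\"ezel and Lalley \cite{GL} for symmetric walks on surface groups, and by Gou\"ezel \cite{Gouezel} for symmetric walks on all non-elementary hyperbolic groups. The last two papers find the leading singularity of the Green function along the real axis, and then use self-adjointness for the Tauberian step. Transfer operators of flows are not self-adjoint, so we need to continue the Green function analytically around its singularity. This gives more even for random walks, where \cite{GL} and \cite{Gouezel} obtain the first term of the following expansion.

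\begin{theorem}\label{th:walk}
Let $\mu$ be a symmetric, aperiodic, finitely supported probability measure whose support generates a non-elementary hyperbolic group. Let $\varrho$ be the radius of convergence of $\sum_n\mu^{*n}(e)r^n$. Near $r=\varrho$, this series is a holomorphic function of $\sqrt{\varrho-r}$. There are constants $a_0>0,a_1,a_2,\ldots$ such that, for every $k$,
\[
\mu^{*n}(e)=\varrho^{-n}n^{-3/2}\left(a_0+\frac{a_1}{n}+\cdots+\frac{a_k}{n^k}+O(n^{-k-1})\right).
\]
\end{theorem}

In section \ref{sec:green} we reduce the flow to a random walk with long steps, in the spirit of \cite{Lalley86}. In section \ref{sec:ancona} we prove Ancona inequalities at the critical parameter. These two sections adapt the methods of \cite{GL} and \cite{Gouezel}; Ancona inequalities for group extensions of Markov maps were also obtained by Bispo and Stadlbauer \cite{BS}. The main new step is in section \ref{sec:singularity}. There the logarithm of the whole Green function is treated as the unknown in a differential equation. After a change of time, the equation is holomorphic in a scale of Banach spaces, and the abstract Cauchy--Kovalevskaya theorem carries the solution through the critical point. The theorems are deduced in section \ref{sec:count}.

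\section{Anosov flows and Green functions}\label{sec:green}

We assume the hypotheses of Theorem \ref{th:main} throughout. The letters $C$ and $c$ denote positive constants which may change from line to line, and $A\asymp B$ means $cB\le A\le CB$.

Code the flow by a Markov family of small rectangles \cite{Bowen}, \cite{Ratner}. The lifted rectangles and their allowed transitions form a locally finite directed graph with vertex set $V$. The group $G$ acts freely on $V$ with finitely many orbits, and transitivity of $\wtX^t$ makes the graph strongly connected (Lemma 7.3 of \cite{DS}). A \emph{path} $w$ is a finite directed path, and $|w|$ is its number of edges.

Give $V$ the graph metric $d$, ignoring directions, and write $x\sim x'$ for neighbours. Then $V$ is quasi-isometric to $G$, and so is hyperbolic. Fix $o\in V$ and put $|x|=d(o,x)$. We write $[x,y]$ for a geodesic, $(x|y)_z$ for the Gromov product and $\partial V$ for the boundary. The word \emph{near} means within a bounded distance. The \emph{median} of three points is a point near all three sides of their triangle. We use two standard facts (see \cite{CDP}).

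\begin{itemize}
\item[(G1)] For all $x,y,a\in V$ there is $g\in G$ such that $|go|$, $(x|ga)_o$ and $(y|ga)_o$ are at most $C$. This holds because $G$ is non-elementary.
\item[(G2)] There are $\theta_0\in(0,1)$ and a $G$-invariant family of symmetric functions $\rho_z(x,y)\asymp\theta_0^{(x|y)_z}$ such that $|\rho_z(x,y)-\rho_z(x,y')|\le C\theta_0^{d(z,y)}$ for $y\sim y'$. One may take the Floyd distance based at $z$, plus $\theta_0^{d(z,x)}+\theta_0^{d(z,y)}$.
\end{itemize}
The triangle inequality also gives, for $0<\theta<1$,
\begin{equation}\label{eq:geodsum}
\sum_{v\in[x,y]}\theta^{d(z,v)}\le \frac{2}{1-\theta}\,\theta^{(x|y)_z}.
\end{equation}

An \emph{interaction} is a $G$-invariant real function $U$ on paths of positive length with $|U(w)|\le C\vartheta^{|w|}$, for some $\vartheta<1$. Let $S(w)$ be the sum of $U$ over all subpaths of $w$. If $w$ runs from $x$ to $gx$, it extends to a bi-infinite path invariant under $g$, which codes a periodic orbit $\gamma$ (not necessarily prime). Let $S^\circ(w)$ be the sum of $U$ over the subpaths of this extension which start in one period.

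Write a H\"older function on the subshift as a telescoping sum of locally constant functions. This associates to each H\"older function $\varphi$ on $M$ an interaction $U_\varphi$ with $S^\circ_\varphi(w)=\int_\gamma\varphi$. Moreover, $S_\varphi(w)$ differs by $O(1)$ from the integral of $\varphi$ along any orbit segment coded by $w$.

Besides $\varphi$, we fix real H\"older functions $\psi>0$ and $\chi$. Put
\begin{gather*}
p_s(w)=e^{S_\varphi(w)-sS_1(w)},\qquad p_s^\chi(w)=p_s(w)e^{iS_\chi(w)},\\
K_s(x,y)=\sum_{w:x\to y}p_s(w),\qquad K^\chi_s(x,y)=\sum_{w:x\to y}p^\chi_s(w),
\end{gather*}
where paths of length zero are included. For real $s$ in a bounded set, $p_s(ww')\asymp p_s(w)p_s(w')$. From now on, $h$ denotes the abscissa of convergence of $K_s(x,y)$, which is independent of $x$ and $y$. The proof of Theorem \ref{th:main} will identify it with the growth rate in that statement.

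Recoding by longer blocks changes neither $\vartheta$ nor $h$. So, given $\eta>0$, we may assume that $U_\varphi,U_1,U_\psi,U_\chi$ are bounded by $\eta\vartheta^{|w|}$ for $|w|\ge2$. We may also add $a\vartheta^{|w|}$ to an interaction on all paths with $|w|\ge2$, and subtract $a\sum_{j\ge2}\vartheta^j$ on edges. In this way we arrange that $U_1$ and $U_\psi$ are non-negative, and positive on edges, and that $U_\varphi(w)\ge(h+1)U_1(w)$ for $|w|\ge2$.

Call the subpaths of length at least two \emph{bonds}, and put $U=U_\varphi-sU_1+iU_\chi$. Expanding the second product in
\begin{equation}\label{eq:bonds}
p^\chi_s(w)=\prod_{\text{edges}}e^{U}\prod_{\text{bonds}}\bigl(1+(e^{U}-1)\bigr)
\end{equation}
gives a sum over sets of bonds. An interior vertex of $w$ is a \emph{cut} if it is interior to none of the chosen bonds. For $|w|\ge1$, let $q_s(w)$ be the sum of the terms with no cut, and put $Q_s(x,y)=\sum_{w:x\to y}q_s(w)$. Splitting paths at their cuts gives
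\[
K^\chi_s=\sum_{n\ge0}Q_s^n,
\]
where kernels are multiplied as matrices and the identity holds for each path length separately. Let $\dot Q^\psi_s$ be the derivative of $Q_s$ when $\varphi$ is varied in the direction $\psi$. In particular $\dot Q_s^1=-\partial_sQ_s$.

\begin{lemma}\label{lem:blocks}
If $\eta$ is small enough, there are $\epsilon_0\in(0,1)$ and $c_1>0$ such that $|q_s(w)|\le Ce^{-c_1|w|}p_\sigma(w)$ for $|s-h|\le\epsilon_0$ and $\sigma\in I:=[h,h+\epsilon_0]$. Furthermore,
\begin{equation}\label{eq:Qbound}
|Q_s(x,y)|+|\dot Q^\psi_s(x,y)|+|\partial_s\dot Q^\psi_s(x,y)|\le Ce^{-c_1d(x,y)}K_\sigma(x,y).
\end{equation}
\end{lemma}

\begin{proof}
A set of bonds with no cut has total length at least $|w|-1$. So the sum over such sets of $\prod|e^U-1|$ is at most
\[
\vartheta^{(|w|-1)/2}\prod_{\text{bonds }b}\bigl(1+C\eta\vartheta^{|b|/2}\bigr)\le \vartheta^{(|w|-1)/2}e^{C\eta|w|}.
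\]
The product over edges has modulus at most $e^{C\epsilon_0|w|}p_\sigma(w)$. Choose $\eta$ and $\epsilon_0$ small. The same bound holds with $\varphi+\epsilon\psi$ in place of $\varphi$, for complex $\epsilon$ and $s$ with $|\epsilon|,|s-h|\le2\epsilon_0$. Cauchy's estimates then give (\ref{eq:Qbound}).
\end{proof}

Until section \ref{sec:count} we take $\chi=0$. For $s\in I$, every term in the expansion of (\ref{eq:bonds}) is then non-negative and decreasing in $s$, and $\dot Q_s^\psi\ge0$. Both $Q_s$ and $\dot Q_s^\psi$ are bounded below on edges.

\begin{lemma}\label{lem:basic}
The kernel $K_h$ is finite. Uniformly for $s\in I$, the kernel $K=K_s$ satisfies $K(x,x)\asymp1$ and
\begin{gather}
K(x,y)K(y,z)\le CK(x,z),\label{eq:super}\\
|\log K(x,y)-\log K(x',y')|\le C\bigl(d(x,x')+d(y,y')\bigr),\label{eq:harnack}\\
\sum_{y:\,d(x,y)=n}K(x,y)K(y,x)\le C.\label{eq:sphere}
\end{gather}
\end{lemma}

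\begin{proof}
Let $s>h$. The first passage kernel $F(x,y)=K(x,y)/K(y,y)$ of $Q_s$ satisfies $F(x,y)F(y,z)\le F(x,z)$ and $F(x,y)\ge e^{-Cd(x,y)}$. If $h<s'<s$ then $Q_{s'}\ge(1+\epsilon)Q_s$ for some $\epsilon>0$. Hence
\[
\sum_yK(o,y)K(y,o)=\sum_n(n+1)Q_s^n(o,o)<\infty.
\]
Put $a_n=\sum_{|go|=n}F(o,go)F(go,o)$. By (G1), any $g,g'\in G$ can be joined by a bounded element $b$ so that $|gbg'o|=|go|+|g'o|+O(1)$. Given $|go|$, the product $gbg'$ determines $(g,g')$ up to boundedly many choices. Thus $a_na_m\le C\sum_{|j|\le C}a_{n+m+j}$. The sequence $a_n$ is summable, so it attains its maximum. Taking $n=m$ to be a maximizer gives $a_n\le C$, uniformly in $s$.

For $x\ne o$, let $K^{(x)}$ be the total $Q_s$-weight of loops at $o$ which avoid $x$. Then $F(o,x)F(x,o)=1-K^{(x)}/K(o,o)$. Following such a loop by a fixed simple path to $x$ shows that $1\ge F(o,x)F(x,o)\ge c_xK^{(x)}$. So if $K_s(o,o)\to\infty$ as $s\downarrow h$, then $F(o,x)F(x,o)\to1$ for every $x$. This contradicts $a_n\le C$, since $G$ has exponential growth. Hence $K_h$ is finite and $K\asymp F$, and the remaining statements follow.
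\end{proof}

The next lemma is a form of Kesten's pattern argument \cite{Kesten}.

\begin{lemma}\label{lem:pattern}
Fix a path $w_0$. For all $x,y$ and $n$, the quantity $Ce^{-cn}K_h(x,y)$ bounds
\begin{enumerate}
\item the weight $p_h(w)$ of any one path of length $n$ from $x$ to $y$, and
\item the total weight of all such paths which contain no translate of $w_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Inserting $k$ closed paths of bounded length into a path multiplies its weight by at least $c^k$.

(i) Choose $N$ so that each vertex lies on two distinct closed paths of length $N$. Split $w$ into segments of length $N$. Before each segment we may insert a closed path of length $N$ which differs from that segment. Different sets of insertions give different paths, so $p_h(w)(1+c)^{\lfloor n/N\rfloor}\le K_h(x,y)$.

(ii) At each vertex fix, equivariantly, a closed path containing a translate of $w_0$. Insert these at $k$ of the $n$ positions of $w$. The new path contains at most $Ck$ translates of $w_0$, and each insertion is near one of them. So it arises in at most $C^k$ ways. The total weight $W$ therefore satisfies $\binom nkc^kW\le C^kK_h(x,y)$. Take $k=\lfloor\epsilon n\rfloor$ with $\epsilon$ small.
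\end{proof}

\begin{lemma}\label{lem:symmetry}
If $(X,\varphi)$ is reversible then $K_s(x,y)\asymp K_s(y,x)$, uniformly for $s\in I$.
\end{lemma}

\begin{proof}
Let $P$ be the pressure of $\varphi$, and let $\tilde\mu$ be the lift of its equilibrium state. By uniqueness of equilibrium states, $\iota$ preserves $\tilde\mu$. Let $B_x\subset\wtM$ be the flow box coded by the vertex $x$. The Gibbs property and Proposition 6.1 of \cite{PP} show that the points of $B_x$ which follow a path $w$ have measure $\asymp p_P(w)$. Therefore
\[
K_s(x,y)\asymp\int_0^\infty e^{(P-s)T}\,\tilde\mu\bigl(B_x\cap\wtX^{-T}B_y\bigr)\,dT.
\]
The measure in the integrand equals $\tilde\mu(\iota B_y\cap\wtX^{-T}\iota B_x)$. Since $\iota$ commutes with $G$, the set $\iota B_x$ is covered by boxes $B_{x'}$ with $x'$ near $x$. Now apply (\ref{eq:harnack}).
\end{proof}

\section{Ancona inequalities}\label{sec:ancona}

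In this section $K=K_s$, and the weight of a set of paths is the sum of $p_s$ over the set. All estimates are uniform for $s\in I$. We write $B(z,m)$ for the open ball. The random barriers in the following proof are Gou\"ezel's \cite{Gouezel}.

\begin{lemma}\label{lem:barrier}
Given $C_1$, there is $\epsilon>0$ such that the following holds for large $m$. If $a,b\in B(z,10m)$ and $(a|b)_z\le C_1$, then the paths from $a$ to $b$ which avoid $B(z,m)$ have weight at most $\exp(-e^{\epsilon m})$.
\end{lemma}

\begin{proof}
If $G$ is virtually free then $V$ is quasi-isometric to a tree, and there are no such paths. So assume reversibility. By Lemma \ref{lem:symmetry} and (\ref{eq:sphere}), the sum of $K^2$ over any sphere is bounded.

We may suppose that $a,b\notin B(z,m)$. Put $u(v)=\rho_z(a,v)$ and $N=\lceil e^{\epsilon m}\rceil$. Then $u(b)\ge c_2$ for a constant $c_2>0$, while $u(a)<c_2/2$ for large $m$. Divide $[c_2/2,c_2]$ into $2N+1$ equal intervals. For $1\le i\le N$, choose $t_i$ uniformly and independently in the $2i$-th interval. Put $A_0=\{a\}$, $A_{N+1}=\{b\}$ and
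\[
A_i=\{v\notin B(z,m):|u(v)-t_i|\le C\theta_0^{d(z,v)}\},
\]
with the constant from (G2). Each of our paths visits $A_0,\ldots,A_{N+1}$ in order. By the Cauchy--Schwarz inequality, their weight is at most $\prod_{i=0}^NCE_i^{1/2}$, where $E_i$ is the sum of $K(v,v')^2$ over $A_i\times A_{i+1}$.

A vertex $v$ lies in $A_i$ with probability at most $CN\theta_0^{d(z,v)}$. So $E_0$ and $E_N$ have expectation at most $CN\sum_k\theta_0^{\max(m,k-10m)}\le CNm\theta_0^m$.

Now let $0<i<N$ and $(v,v')\in A_i\times A_{i+1}$. If $\epsilon$ is small then $|u(v)-u(v')|\ge c/N$. By (G2) and (\ref{eq:geodsum}), this forces $(v|v')_z\le C\log N$. A $G$-orbit of pairs at distance $k$ contains at most $(k+1)N^C$ pairs satisfying this inequality. Also $d(z,v)+d(z,v')\ge\max(k,2m)$. Hence $E_i$ has expectation at most
\[
CN^C\sum_k(k+1)\theta_0^{\max(k,2m)}\le CN^Cm^2\theta_0^{2m}.
\]
For small $\epsilon$ and large $m$, we can therefore choose the $t_i$ so that every $E_i$ is at most $\theta_0^{m/2}$. The result follows.
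\end{proof}

\begin{lemma}\label{lem:track}
Given $C_2$, there is a sequence $\epsilon_n\to0$ with the following property. For any $x,y,z$, consider the paths from $x$ to $y$ with a subpath which avoids $B(z,n)$ and whose endpoints satisfy $(x_1|y_1)_z\le C_2$. These have weight at most $\epsilon_nK(x,y)$.
\end{lemma}

\begin{proof}
After changing $n$ by a constant, we may move $z$ onto $[x_1,y_1]$. Let $D(\cdot)$ be the distance to the subpath. Choose $z'\in[x_1,y_1]$ to maximize $D(z')-d(z,z')/10$, and put $m=D(z')$. Then $m\ge n$ and $d(z,z')\le10m$.

The two points of $[x_1,y_1]$ at distance $5m$ from $z'$ lie within $3m/2$ of vertices $a,b$ of the subpath. (If one of these points does not exist, take the corresponding endpoint as $a$ or $b$.) Thinness of quadrilaterals gives $(a|b)_{z'}\le C_1$, for a constant $C_1$. So Lemma \ref{lem:barrier} applies to the part of the path between $a$ and $b$.

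There are at most $e^{Cm}$ choices for $(z',a,b)$, and all three points are within $20m$ of $z$. By (\ref{eq:harnack}), the total weight is at most
\[
\sum_{m\ge n}e^{Cm}\exp(-e^{\epsilon m})K(x,z)K(z,y).
\]
Now use (\ref{eq:super}).
\end{proof}

Choose $n$ with $\epsilon_n<1/2$. If $z$ is near $[x,y]$, then at least half of the weight $K(x,y)$ comes from paths which meet $B(z,n)$. This gives Ancona's inequality
\begin{equation}\label{eq:ancona}
K(x,y)\asymp K(x,z)K(z,y)\qquad\text{for $z$ near $[x,y]$.}
\end{equation}
If $z$ is the median of $x,a,y$, it follows that $K(x,a)K(a,y)/K(x,y)\asymp K(z,a)K(a,z)$. Summing over the possible medians and using (\ref{eq:sphere}), we get
\begin{equation}\label{eq:branch}
\sum_{a:\,d(x,a)=n}K(x,a)K(a,y)\le C(n+1)K(x,y).
\end{equation}
The same bound holds for the sum over $d(a,y)=n$.

\begin{proposition}\label{prop:strong}
There is $\theta_*<1$ such that, for $x\sim x'$ and $y\sim y'$,
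\[
\left|\log\frac{K(x,y)K(x',y')}{K(x',y)K(x,y')}\right|\le C\theta_*^{d(x,y)}.
\]
\end{proposition}

\begin{proof}
The function $u=K(\cdot,y')/K(\cdot,y)$ satisfies $u\asymp1$. Fix a large integer $R$. Let $z_j$ be the point of $[x,y]$ at distance $jR$ from $x$, and put $\Omega_j=\{v:(v|y)_x\ge jR\}$. Let $\osc_j$ be the oscillation of $u$ outside $\Omega_j$.

Suppose that $1\le j\le J:=\lfloor d(x,y)/R\rfloor-3$ and $v\notin\Omega_j$. Put $z=z_{j+1}$. Choose a random sequence of $Q_s$-steps from $v$ to $y$, with probability proportional to its weight. Let $v_*$ be its first point in $\{z\}\cup\Omega_{j+2}$. Since $y,y'\in\Omega_{j+2}$, the first passage decomposition of $K(v,y')$ shows that $u(v)$ is the expectation of $u(v_*)$.

We first bound the probability that $v_*=z$ from below. By (\ref{eq:ancona}), the sequence visits $z$ with probability at least $2c_3$, where $c_3>0$ is independent of $R$. Suppose that it visits some $b\in\Omega_{j+2}$ before $z$. Then $(v|b)_z$ is bounded. By Lemma \ref{lem:track}, the underlying path goes from $v$ to such a point $b$ without meeting $B(z,n)$ with probability at most $\epsilon_n$. Otherwise it contains a subpath of length at least $R$ from $B(z,n)$ to $z$. For fixed $n$, this has probability tending to zero as $R\to\infty$, by (\ref{eq:super}), (\ref{eq:harnack}) and the finiteness of $K_h$. Choosing $n$ and then $R$ large, we have $v_*=z$ with probability at least $c_3$.

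Next let $k\ge4$ and $z'=z_{j+3}$. If $a\notin\Omega_{j+2}$ and $b\in\Omega_{j+k}$, then $z'$ is near $[a,b]$ and $d(z',b)\ge(k-3)R$. By (\ref{eq:Qbound}), (\ref{eq:ancona}) and (\ref{eq:branch}), the probability that $v_*\in\Omega_{j+k}$ is at most
\[
C\sum_{a}e^{-c_1d(a,z')}\frac{K(v,a)K(a,z')}{K(v,z')}\sum_{b\in\Omega_{j+k}}e^{-c_1d(z',b)}\frac{K(z',b)K(b,y)}{K(z',y)}\le Ce^{-c(k-3)R}.
\]
Comparing two starting points $v$ now gives
\[
\osc_j\le(1-c_3)\osc_{j+4}+C\sum_{k\ge4}e^{-c(k-3)R}\osc_{j+k+1}.
\]
Take $R$ large and $\theta<1$ close to $1$. Since $\osc_j$ is bounded, downward induction gives $\osc_j\le C\theta^{J-j}$. Finally, $x,x'\notin\Omega_1$.
\end{proof}

\section{The singularity of the Green function}\label{sec:singularity}

Fix $\theta_1<\theta_2<1$, with $\theta_1$ larger than $\theta_0$, $\theta_*$ and $e^{-c_1/4}$. Constants below are uniform for $\theta\in[\theta_1,\theta_2]$. Let $\Delta_1$ and $\Delta_2$ denote differences between neighbours in the first and second variables. We use three Banach spaces of complex functions.

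\begin{itemize}
\item $\cB_\theta$ consists of the $G$-invariant functions $f$ on $V\times V$ for which
\[
\|f\|_\theta=\sup\bigl\{|f(x,x)|,\ |\Delta_1f(x,y)|,\ |\Delta_2f(x,y)|,\ \theta^{-d(x,y)}|\Delta_1\Delta_2f(x,y)|\bigr\}
\]
is finite.
\item $\cL_z$ consists of the bounded functions $\Phi$ on $V$ with $|\Phi(a)-\Phi(a')|\le C\theta_2^{d(z,a)}$ for $a\sim a'$. These extend continuously to $V\cup\partial V$. We put $\cL=\cL_o$.
\item $\cY$ consists of the bounded $G$-invariant functions $Y$ on $V\times V$ with $|\Delta_2Y(a,y)|\le C\theta_2^{d(a,y)}$.
\end{itemize}

The norms on $\cL_z$ and $\cY$ are the supremum norm plus the best constant $C$. By (\ref{eq:geodsum}), every $f\in\cB_\theta$ satisfies
\begin{equation}\label{eq:diff}
|\Delta_1f(x,a)-\Delta_1f(x,y)|\le C\|f\|_\theta\,\theta^{(a|y)_x},
\end{equation}
and similarly for $\Delta_2$. Summing along $[x,z]$ gives
\begin{equation}\label{eq:additive}
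f(x,y)=f(x,z)+f(z,y)+O(\|f\|_\theta)\qquad\text{for $z$ near $[x,y]$.}
\end{equation}

Put $f_s=\log K_s$ for $s\in I$. By Proposition \ref{prop:strong}, this family is bounded in $\cB_{\theta_*}$. It is pointwise continuous in $s$, and $\Delta_1f_s(x,\cdot)$ and $\Delta_2f_s(\cdot,y)$ are equicontinuous on $V\cup\partial V$. So $s\mapsto f_s$ is continuous in $\cB_{\theta_1}$. Write
\[
H_f(a)=e^{f(o,a)+f(a,o)}.
\]
By (\ref{eq:sphere}), if $\|f-f_h\|_{\theta_2}\le\eta_1$ then $\sum_{|a|=n}|H_f(a)|\le Ce^{2\eta_1n}$. We take $\eta_1$ so small that $\sum_a\theta_2^{|a|}|H_f(a)|$ is bounded on this ball, and decrease it further when necessary.

The next proposition continues sums involving $H_f$ meromorphically in $f$. It plays the role of the transfer operator on Cannon's automaton in \cite{GL} and \cite{Gouezel}.

\begin{proposition}\label{prop:sum}
On a ball about $f_h$ in $\cB_{\theta_2}$ there are a holomorphic function $\lambda$ and a bounded holomorphic family of bilinear forms $\sS_f$ on $\cL\times\cY$ with the following properties.
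\begin{enumerate}
\item If $s>h$ is close to $h$ then $\lambda(f_s)<1$. For all $f$ in a neighbourhood of $f_s$,
\[
\sum_a\Phi(a)Y(a,o)H_f(a)=\frac{\sS_f(\Phi,Y)}{1-\lambda(f)},
\]
and the series converges absolutely.
\item If $\lambda(f_h)=1$ then $\sS_{f_h}(\Phi,Y)=\nu(\Phi)\alpha(Y)$. Here $\nu$ is a positive measure with support $\partial V$, and $\alpha(Y)>0$ whenever $Y$ is real and $\inf Y>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a small $c_0>0$ and then a large $R$. For $g$ in the finite set $G_R=\{g:R\le|go|\le3R\}$, put
\[
\xi_g(x)=\max\bigl(\rho_o(g^{-1}o,x)-c_0,\,0\bigr).
\]
We have $\xi_g(x)\ge c_0$ if $go$ is near $[o,gx]$, where the meaning of ``near'' is fixed before $c_0$ is chosen. Conversely, $\xi_g(x)>0$ implies that $(g^{-1}o|x)_o$ is bounded independently of $R$, and hence that $|gx|\ge|x|+1$. The function
\[
N(v)=1_{\{|v|<2R\}}+\sum_{g\in G_R}\xi_g(g^{-1}v)
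\]
belongs to $\cL$ and is at least $c_0$. Define
\[
\cT_f\Phi(x)=\sum_{g\in G_R}\frac{\xi_g(x)}{N(gx)}\,\frac{H_f(gx)}{H_f(x)}\,\Phi(gx).
\]
By (\ref{eq:diff}), this is a holomorphic family of bounded operators on $\cL$.

Let $\Sigma_f(\Phi,Y)$ denote the series in (i). Insert $1=N(v)/N(v)$ into its term at $v$, and substitute $v=gx$. Whenever the series converges absolutely, we obtain
\begin{equation}\label{eq:renewal}
\Sigma_f(\Phi,Y)=E_f(\Phi,Y)+\Sigma_f(\cT_f\Phi,Y),
\end{equation}
where
\begin{multline*}
E_f(\Phi,Y)=\sum_{|v|<2R}\frac{\Phi(v)Y(v,o)H_f(v)}{N(v)}\\
+\sum_{x}\sum_{g\in G_R}\frac{\xi_g(x)\Phi(gx)H_f(gx)}{N(gx)}\bigl(Y(x,g^{-1}o)-Y(x,o)\bigr).
\end{multline*}
The last bracket is $O(\theta_2^{|x|})$. So $E_f$ is a bounded holomorphic family of bilinear forms on the whole ball.

Now let $f$ be real, so that $\cT=\cT_f$ is a positive operator. By (G1), $\cT1\ge c$. Put $\lambda=\lim_n\|\cT^n1\|_\infty^{1/n}>0$. Since each branch increases $|x|$,
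\[
\|\cT^n\Phi\|_\cL\le\theta_2^n\|\cT^n1\|_\infty\|\Phi\|_\cL+C_n\|\Phi\|_\infty.
\]
The unit ball of $\cL$ is precompact in the supremum norm. By Hennion's theorem \cite{Hennion}, the essential spectral radius of $\cT$ is at most $\theta_2\lambda$, and its spectral radius is $\lambda$. By positivity, $\lambda$ is a pole of the resolvent. It has a non-negative eigenfunction $\Phi_0$ and a positive eigenmeasure $\nu$.

If $\Phi\in\cL$ vanishes on $\partial V$ then $\Phi(x)=O(\theta_2^{|x|})$, so $\|\cT^n\Phi\|_\infty\le C\theta_2^n\|\cT^n1\|_\infty$. Hence $\nu$ is supported on $\partial V$, and no $\lambda$-eigenfunction vanishes identically there.

Let $O\subset V\cup\partial V$ be an open set meeting $\partial V$, and let $x\in V\cup\partial V$. By (G1), there is $g\in G$, with $|go|$ as large as we wish, such that $gx\in O$ and $go$ is near $[o,gx]$. Subdividing this geodesic writes $g=g_1\cdots g_n$, with $g_i\in G_R$ and $\xi_{g_i}(g_{i+1}\cdots g_nx)\ge c_0$. Thus if $\Phi\ge0$ is not identically zero on $\partial V$, then $\sum_n\cT^n\Phi(x)>0$ for all $x$.

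It follows that $\Phi_0>0$ everywhere and that $\nu$ has support $\partial V$. The first of these makes $\lambda^{-n}\cT^n$ bounded in the supremum norm, so there is no Jordan block. Given another real $\lambda$-eigenfunction, subtract the multiple of $\Phi_0$ which leaves it non-negative with a zero. The difference must vanish identically. So $\lambda$ is an algebraically simple eigenvalue.

By perturbation theory, this eigenvalue of $\cT_{f_h}$ continues to a holomorphic function $\lambda(f)$, which is the spectral radius for real $f$ near $f_h$. For $s>h$ we know that $\sum_aH_{f_s}(a)<\infty$. Applying (\ref{eq:renewal}) to $\Phi_0$ and $Y=1$, and noting that $E_{f_s}(\Phi_0,1)>0$, gives $\lambda(f_s)<1$. Hence $\lambda(f_h)\le1$, and $(1-\lambda(f))(1-\cT_f)^{-1}$ is holomorphic near $f_h$. Put
\[
\sS_f(\Phi,Y)=E_f\bigl((1-\lambda(f))(1-\cT_f)^{-1}\Phi,\,Y\bigr).
\]
For real $f$, repeated substitution gives $\sum_aH_f(a)=\sum_nE_f(\cT_f^n1,1)$, which is finite if $\lambda(f)<1$. Since $|H_f|=H_{\mathrm{Re}f}$, this proves absolute convergence near $f_s$. Then (\ref{eq:renewal}) gives (i).

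If $\lambda(f_h)=1$, normalize so that $\nu(\Phi_0)=1$. Then $\sS_{f_h}(\Phi,Y)=\nu(\Phi)\alpha(Y)$, with $\alpha(Y)=E_{f_h}(\Phi_0,Y)$. Letting $s\downarrow h$ in (i) shows that $\alpha(Y)\ge\alpha(1)\inf Y$ for real $Y$, and $\alpha(1)>0$.
\end{proof}

For $|s-h|<\epsilon_0$ and $\|f-f_h\|_\theta<\eta_1$, define
\[
Y^\psi_{s,f}(a,y)=\sum_b\dot Q^\psi_s(a,b)\,e^{f(b,y)-f(a,y)}.
\]
By (\ref{eq:Qbound}) and (\ref{eq:branch}), the terms with $d(a,b)=n$ have total modulus at most $Ce^{-c_1n/2}$, provided that $\eta_1$ is small. By (\ref{eq:diff}), replacing $y$ by a neighbour multiplies each of them by $1+O(\theta^{d(a,y)-n})$. So $Y^\psi_{s,f}$ is bounded and holomorphic as an element of $\cY$, and
\begin{equation}\label{eq:Y}
|\Delta_2Y^\psi_{s,f}(a,y)|\le C\theta^{d(a,y)}.
\end{equation}
For $s\in I$ and $f=f_s$, we have $Y^\psi_{s,f}\ge c$ and $(\dot Q_s^\psi K_s)(a,y)=Y^\psi_{s,f}(a,y)K_s(a,y)$.

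Differentiating $K_s=\sum_nQ_s^n$ gives $-\partial_sK_s=K_s\dot Q_s^1K_s$ for $s>h$. In other words,
\begin{equation}\label{eq:riccati}
-\bigl(1-\lambda(f_s)\bigr)\,\partial_sf_s=\cV(s,f_s),
\end{equation}
where
\[
\cV(s,f)(x,y)=\bigl(1-\lambda(f)\bigr)\sum_aY^1_{s,f}(a,y)\,e^{f(x,a)+f(a,y)-f(x,y)}.
\]
The following estimate is the key to the paper.

\begin{lemma}\label{lem:field}
Let $\theta_1\le\theta<\theta'\le\theta_2$. Then $\cV$ continues to a holomorphic map from $\{|s-h|<\epsilon_0,\ \|f-f_h\|_\theta<\eta_1\}$ to $\cB_{\theta'}$, and
\[
\|\cV(s,f)\|_{\theta'}\le \frac{C}{\theta'-\theta}.
\]
\end{lemma}

\begin{proof}
Write $Y=Y^1_{s,f}$. Say that a function of $a$ has \emph{size $B$ at $z$} if it equals
\[
\bigl(\Phi(a)Y(a,z)+\Psi(a)\bigr)e^{f(z,a)+f(a,z)},
\]
where $\|\Phi\|_{\cL_z}\le B$ and $|\Psi(a)|\le B\theta_2^{d(z,a)}$. Translating by $G$ and moving the base point by a bounded amount, we may take $z=o$ at the cost of a constant. So Proposition \ref{prop:sum} continues $1-\lambda(f)$ times the sum of such a function, with bound $CB$. In our applications $\Phi$ and $\Psi$ depend holomorphically on $(s,f)$. Linear identities between the continued sums remain valid, since they hold on a non-empty open set where all the series converge absolutely.

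Let $z_0,\ldots,z_n$ be the vertices of $[x,y]$. For a small constant $c_0>0$, consider the functions
\[
a\mapsto\max\bigl(\min(\rho_{z_j}(x,a),\rho_{z_j}(y,a))-c_0,\,0\bigr).
\]
The $j$-th function is supported where $z_j$ is near the median of $x,a,y$, and their sum is at least $c_0$. Dividing by the sum gives a partition of unity $\omega_0,\ldots,\omega_n$ with $\|\omega_j\|_{\cL_{z_j}}\le C$.

Fix $j$ and put $z=z_j$. The following estimates are for $a$ in or adjacent to the support of $\omega_j$. Put $\Gamma(x,y)=e^{f(x,a)+f(a,y)-f(x,y)}$. By (\ref{eq:additive}) and (\ref{eq:diff}), $\Gamma(x,y)e^{-f(z,a)-f(a,z)}$ is bounded in $\cL_z$. By (\ref{eq:Y}) and (\ref{eq:geodsum}), $Y(a,y)=Y(a,z)+O(\theta^{d(z,a)})$. So $\omega_jY(a,y)\Gamma(x,y)$ has size $C$ at $z$. Summing over $j$ continues $\cV(s,f)(x,y)$, and bounds it when $x=y$.

Now let $x'\sim x$ and $y'\sim y$, and keep the same partition of unity. We have
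\begin{gather*}
\Gamma(x',y)=\Gamma(x,y)(1+A),\qquad\Gamma(x,y')=\Gamma(x,y)(1+B),\\
\Gamma(x',y')=\Gamma(x,y)(1+A)(1+B)(1+D),
\end{gather*}
where
\begin{gather*}
1+A=e^{\Delta_1f(x,a)-\Delta_1f(x,y)},\qquad 1+B=e^{\Delta_2f(a,y)-\Delta_2f(x,y)},\\
1+D=e^{-\Delta_1\Delta_2f(x,y)}.
\end{gather*}
By (\ref{eq:diff}), $|A|\le C\theta^j$. Moving $a$ to a neighbour changes $A$ by $O(\theta^{d(x,a)})=O(\theta^{j+d(z,a)})$. Thus $A$ is $O(\theta^j)$ in $\cL_z$. In the same way, $B$ is $O(\theta^{n-j})$ in $\cL_z$. The term $D$ does not depend on $a$, and is $O(\theta^n)$. Finally, write $Y$ and $Y'$ for $Y(a,y)$ and $Y(a,y')$. Then (\ref{eq:Y}) gives $Y'-Y=O(\theta^{n-j+d(z,a)})$.

So the two first differences of $Y\Gamma$, multiplied by $\omega_j$, have sizes $C\theta^j$ and $C\theta^{n-j}$ at $z$. The mixed difference is
\[
\Gamma(x,y)\bigl[\,ABY+A(1+B)(Y'-Y)+D(1+A)(1+B)Y'\,\bigr],
\]
and its product with $\omega_j$ has size $C\theta^n$. Summing over $j$, we conclude that $\Delta_1\cV$ and $\Delta_2\cV$ are bounded, and that
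\[
|\Delta_1\Delta_2\cV(x,y)|\le C(n+1)\theta^n\le\frac{C}{\theta'-\theta}\,(\theta')^{n}.
\]
The map $\cV$ is bounded in $\cB_{\theta'}$ and each of its coordinates is holomorphic, so it is holomorphic.
\end{proof}

We use the abstract Cauchy--Kovalevskaya theorem in the following form.

\begin{proposition}[Nirenberg \cite{Nirenberg}, Nishida \cite{Nishida}]\label{prop:CK}
Let $E_\theta$, $\theta_1\le\theta\le\theta_2$, be complex Banach spaces with $E_\theta\subset E_{\theta'}$ and $\|\cdot\|_{\theta'}\le\|\cdot\|_\theta$ for $\theta<\theta'$. Suppose that, for all $\theta<\theta'$, a map $W$ sends the ball of radius $\eta_1$ in $E_\theta$ holomorphically into $E_{\theta'}$, with $\|W\|_{\theta'}\le C/(\theta'-\theta)$. Then, for each $\theta>\theta_1$, the equation $u'=W(u)$, $u(0)=0$, has a holomorphic $E_\theta$-valued solution near $\tau=0$.
\end{proposition}

If $\theta_1<\theta<\theta_2$, this solution agrees for small $\tau\ge0$ with any continuous $E_\theta$-valued solution defined only for real $\tau\ge0$. Indeed, Cauchy's estimate gives $W$ a Lipschitz constant $C/(\theta'-\theta)$ on a smaller ball. Iterating the integral equation $n$ times, with equal steps from $\theta$ to $\theta_2$, bounds the difference of two solutions by $C(Cn\tau)^n/n!$. This tends to zero for small $\tau$.

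\begin{theorem}\label{th:puiseux}
We have $\lambda(f_h)=1$. There is a holomorphic curve $\tau\mapsto(s(\tau),f(\tau))\in\C\times\cB_{\theta_2}$, defined near $0$, such that
\[
s(\tau)=h+s_2\tau^2+O(\tau^3),\qquad s'(\tau)=1-\lambda(f(\tau)),
\]
where $s_2>0$, and such that $f(\tau)=f_{s(\tau)}$ for small $\tau\ge0$. In particular, $f_s$ is a holomorphic function of $\sqrt{s-h}$ near $s=h$.
\end{theorem}

\begin{proof}
For $s>h$, put $B(s)=\sum_aH_{f_s}(a)$. By Proposition \ref{prop:sum}, $B(s)\asymp1/(1-\lambda(f_s))$ near $h$. (If $\lambda(f_h)<1$, both sides are $\asymp1$.)

Let $z\in[x,y]$ and $a\in V$. By (G1), there is $g\in G$ such that $go$ is near $z$, and $z$ is near the median of $x,ga,y$. Then $K_s(x,ga)K_s(ga,y)/K_s(x,y)\asymp H_{f_s}(a)$. Each vertex $ga$ arises from boundedly many pairs $(z,a)$. Since $Y^1\ge c$, we obtain
\begin{equation}\label{eq:tripod}
-\partial_sf_s(x,y)\ge c\,\bigl(d(x,y)+1\bigr)B(s).
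\end{equation}
As $f_s(o,o)$ is bounded, this shows that
\[
\tau(s)=\int_h^s\frac{d\sigma}{1-\lambda(f_\sigma)}
\]
is finite. By (\ref{eq:riccati}), the curve $(s,f_s)$, parametrized by $\tau$, solves
\[
\frac{ds}{d\tau}=1-\lambda(f),\qquad\frac{df}{d\tau}=-\cV(s,f),\qquad (s,f)(0)=(h,f_h).
\]
Lemma \ref{lem:field} and Proposition \ref{prop:CK}, applied in $\C\times\cB_\theta$, extend it holomorphically to a disc about $\tau=0$.

Let $k$ be the order of vanishing of $s(\tau)-h$. If $k=1$ then $K_s(o,o)$ is holomorphic at $h$. This contradicts Landau's theorem on Dirichlet series with positive coefficients. So $k\ge2$ and $\lambda(f_h)=1$.

On the other hand, (\ref{eq:sphere}) gives $\sum_a(|a|+1)H_{f_s}(a)\ge cB(s)^2$. Combined with (\ref{eq:tripod}), this gives $-B'\ge cB^3$, and so $B(s)\le C(s-h)^{-1/2}$. Since $B\asymp1/s'(\tau)\asymp(s-h)^{1/k-1}$, we have $k=2$.
\end{proof}

\section{Counting periodic orbits}\label{sec:count}

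Fix a conjugacy class $\sC$ and an element $g\in\sC$, and let $Z$ be the centralizer of $g$. For a $G$-invariant kernel $A$, put
\[
\Tr A=\sum_{x\in Z\backslash V}A(x,gx).
\]
We have $\Tr(AB)=\Tr(BA)$ whenever the sums converge absolutely. The set
\[
\cD=\{x\in V:|x|\le|\zeta x|\text{ for all }\zeta\in Z\}
\]
meets every $Z$-orbit. It is infinite exactly when $\sC$ is infinite.

\begin{lemma}\label{lem:centralizer}
The product $(x|gx)_o$ is bounded on $\cD$. There is a non-negative $\omega\in\cL$ such that $\sum_{\zeta\in Z}\omega(\zeta x)=1$ for all $x$, $\omega\ge c$ on $\cD$, and $(x|gx)_o$ is bounded on the support of $\omega$.
\end{lemma}

\begin{proof}
Let $x\in\cD$ and $R=(x|gx)_o$. The point $v\in[o,x]$ at distance $\lfloor R\rfloor$ from $o$ is moved a bounded distance by $g$. The vertices with this property form finitely many $Z$-orbits, so $|\zeta v|\le C$ for some $\zeta\in Z$. Then $|x|\le|\zeta x|\le|x|-R+C$, and $R$ is bounded.

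Choose $c_0$ so that $\omega_0(x)=\max(\rho_o(x,gx)-c_0,0)$ is at least $c_0$ on $\cD$. If $\omega_0(\zeta x)>0$ then $\zeta^{-1}o$ is near $[x,gx]$. As $g$ moves this point by exactly $|go|$, it is near the midpoint of $[x,gx]$. So, on the support of $\omega_0$, only a fixed finite set of $\zeta$ contributes to $\sum_\zeta\omega_0(\zeta x)$. Divide $\omega_0$ by this sum.
\end{proof}

For $x\in\cD$ we now have $d(x,gx)\ge2|x|-C$ and, by (\ref{eq:ancona}), $K_s(x,gx)\asymp H_{f_s}(x)$. Hence
\begin{equation}\label{eq:classsum}
\sum_{x\in\cD}e^{-\epsilon d(x,gx)}K_h(x,gx)<\infty\qquad\text{for all }\epsilon>0.
\end{equation}
We again allow a non-zero $\chi$, and define
\[
D^\chi(s)=\sum_{\gamma\in\cP(\sC)}\Bigl(\int_\gamma\psi\Bigr)\exp\Bigl(\int_\gamma(\varphi+i\chi)-s\ell(\gamma)\Bigr).
\]

\begin{lemma}\label{lem:trace}
The series $D^\chi(s)$ converges absolutely for $\mathrm{Re}\,s>h$. The difference $D^\chi(s)-\Tr(\dot Q^\psi_sK^\chi_s)$ extends holomorphically to a disc about $h$.
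\end{lemma}

\begin{proof}
Periodic points of the subshift with period $n$ and Frobenius class $\sC$ correspond to paths $w$ of length $n$ from $x$ to $gx$, with $x\in Z\backslash V$. Let $p^\circ(w)$ be the weight defined using $S^\circ$ in place of $S$, so that $|p^\circ(w)|\asymp|p_s(w)|$. The symbolic analogue of $D^\chi(s)$ is the derivative, in the direction $\psi$, of $\sum_wp^\circ(w)/|w|$.

Expand $p^\circ(w)$ in bonds, which now lie on a circle of length $n$. The weight of a configuration is invariant under rotation. So, if it has $k\ge1$ cuts, we may root it at a cut and replace the factor $1/n$ by $1/k$. These configurations contribute $\sum_k\Tr(Q_s^k)/k$, whose derivative is $\Tr(\dot Q_s^\psi K_s^\chi)$. This identity holds for each total length $n$ separately. For $s$ close to $h$ with $\sigma=\mathrm{Re}\,s>h$, the last trace converges absolutely, by (\ref{eq:Qbound}), (\ref{eq:branch}) and $\sum_xH_{f_\sigma}(x)<\infty$.

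The configurations with no cut contribute $O(e^{-c|w|}p_h(w))$ for each $w$, by the proof of Lemma \ref{lem:blocks}. By (\ref{eq:classsum}), their sum is holomorphic near $h$. It remains to remove the orbits which are not prime and to correct the coding.

The roots of elements of $\sC$ lie in finitely many conjugacy classes, since $G$ is hyperbolic. Lemma \ref{lem:pattern}(i), and the boundedness of $K_h(x,gx)$ on $\cD$, give $|p^\circ(w)|\le Ce^{-c|w|}$ at $s=h$. If $w$ is the $j$-th power of $w_1$, with $j\ge2$, it follows that $|p^\circ(w)|\le Ce^{-c|w|/2}|p^\circ(w_1)|$. We sum over $j$ and $w_1$, using (\ref{eq:classsum}) for the finitely many classes of $w_1$. This shows that the orbits which are not prime contribute a series which converges absolutely near $h$.

A prime periodic orbit of the flow which misses the boundaries of the rectangles has a unique code, with the same period and Frobenius class \cite{Bowen}. The other periodic orbits lie in a closed nowhere dense set, so their codes all omit some fixed word $w_0$. One period of such an orbit in $\cP(\sC)$ is coded by a path which omits $w_0$, from some $x\in\cD$ to a vertex near $gx$. By expansiveness, each such path comes from boundedly many orbits. By Lemma \ref{lem:pattern}(ii) and (\ref{eq:classsum}), the series over these orbits converges absolutely near $h$. So does the series over the symbolic orbits which omit $w_0$.
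\end{proof}

The next lemma deals with the rest of the critical line. It uses a fixed frequency version of Dolgopyat's cancellation argument \cite{Dolgopyat}.

\begin{lemma}\label{lem:line}
Suppose that $S^\circ_\chi(\beta)\notin2\pi\Z$ for some closed path $\beta$ in the lifted graph. Then all the functions $K^\chi_s(x,y)$ extend holomorphically to a fixed disc about $h$, on which
\[
|K^\chi_s(x,y)|\le Ce^{-\epsilon d(x,y)}K_h(x,y)
\]
for some $\epsilon>0$. The function $D^\chi$ is also holomorphic at $h$.
\end{lemma}

\begin{proof}
Let $w^+$ denote the last vertex of a path $w$. On functions of paths, define
\[
T_su(w)=\sum_{\text{edges }b}\frac{p^\chi_s(wb)}{p_s^\chi(w)}\,u(wb).
\]
Let $T_+$ be the same operator with $\chi=0$ and $s=h$. Fix $y$, and let $u_y$ be the indicator function of $\{w^+=y\}$. Then $K^\chi_s(x,y)$ is the value of $\sum_nT_s^nu_y$ at the path of length zero at $x$. The function $k=\sum_nT_+^nu_y$ satisfies $T_+k\le k$ and $k(w)\asymp K_h(w^+,y)$. All constants below are independent of $y$.

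Fix $\vartheta_1\in(\vartheta,1)$. Suppose that $w$ and $w'$ have the same last vertex and the same last $j$ edges. Then the weights which $T_h^n$ gives to any continuation of $w$ and of $w'$ have ratio $1+O(\vartheta_1^j)$. Likewise $k(w')/k(w)=1+O(\vartheta_1^j)$. Use the norm whose unit ball is defined by
\[
|u(w)|\le k(w),\qquad |u(w)-u(w')|\le A\vartheta_1^jk(w)
\]
for all such $w,w',j$. For $\|u\|\le1$ we have
\[
|T_h^nu(w)-T_h^nu(w')|\le C_3(1+A\vartheta_1^n)\vartheta_1^jk(w),
\]
where $C_3$ is independent of $A$. Take $A=4C_3$ and put $\Lambda=(1+T_h)/2$. For large $N$, the function $\Lambda^Nu$ satisfies the second inequality with $A/2$ in place of $A$.

For the first inequality, continue $w$ by a path $v$ of bounded length to a translate of $\beta$. Put $w_1=wv\beta^j$ and $w_2=wv\beta^{j+1}$, with $j$ large and fixed. For large $N$, both appear in the expansion of $\Lambda^Nu(w)$. By (\ref{eq:harnack}), each of their terms in $((1+T_+)/2)^Nk(w)$ is at least $ck(w)$.

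If $|u(w_1)|\le k(w_1)/2$, then the term of $w_1$ in $\Lambda^Nu(w)$ is at most half of its trivial bound. Otherwise $u(w_2)/u(w_1)=1+O(A\vartheta_1^j)$, and the arguments of the two terms differ by $S_\chi^\circ(\beta)+O(A\vartheta_1^j)$. This is bounded away from $2\pi\Z$ when $j$ is large. In either case $|\Lambda^Nu(w)|\le(1-c)k(w)$. Hence $\|\Lambda^N\|\le1-c$.

Replacing $h$ by $s$, and conjugating by $e^{\epsilon d(w^+,y)}$, changes $\Lambda$ by $O(|s-h|+\epsilon)$ in norm. So $\frac12\sum_n((1+T_s)/2)^nu_y$ is holomorphic near $h$, and is bounded by $Ce^{-\epsilon d(w^+,y)}k(w)$. For $\mathrm{Re}\,s>h$ it rearranges to $\sum_nT_s^nu_y$. This proves the first statement.

Taking $\epsilon<c_1$, (\ref{eq:Qbound}) and (\ref{eq:branch}) give the same bound for $\dot Q_s^\psi K_s^\chi$. The second statement now follows from (\ref{eq:classsum}) and Lemma \ref{lem:trace}.
\end{proof}

We will need the following case of Delange's Tauberian theorem \cite{Delange}. Let $\mathcal N$ be non-decreasing, and suppose that $F(s)=\int e^{-sT}d\mathcal N(T)$ converges for $\mathrm{Re}\,s>h>0$. Suppose that $F$ is holomorphic at every point of the line $\mathrm{Re}\,s=h$ other than $h$. Suppose also that $F(s)=A(\sqrt{s-h})/\sqrt{s-h}$ near $h$, with $A$ holomorphic and $A(0)>0$. Then $\mathcal N(T)\sim A(0)e^{hT}/(h\sqrt{\pi T})$.

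\begin{proof}[Proof of Theorem \ref{th:main}]
First let $\psi$ be positive and H\"older continuous, and write $D=D^0$. Put $F=D$ if $\sC$ is infinite and $F=-D'$ if $\sC$ is finite.

By topological mixing and the closing lemma, the lengths of the closed orbits of $\wtX^t$ through any open set are not contained in a discrete subgroup of $\R$. Choose the open set to miss the closed orbits which meet the boundaries of the rectangles. Then, for each $t\ne0$, some closed path $\beta$ has $tS_1^\circ(\beta)\notin2\pi\Z$. Lemma \ref{lem:line}, with the constant function $\chi=-t$, shows that $F$ is holomorphic at $h+it$.

Now take $\chi=0$ and $s>h$ close to $h$. Write $K=K_s$, $H=H_{f_s}$ and $Y^\psi=Y^\psi_{s,f_s}$, and let $\tau$ be the parameter in Theorem \ref{th:puiseux}. We claim that
\begin{equation}\label{eq:claim}
F(s)=\sum_a\Phi_\tau(a)Y^\psi(a,o)H(a)+(\text{a holomorphic function of }\tau),
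\end{equation}
where $\Phi_\tau\in\cL$ is holomorphic in $\tau$, does not depend on $\psi$, and has $\nu(\Phi_\tau)>0$ at $\tau=0$.

Suppose that $\sC$ is infinite. By Lemma \ref{lem:centralizer},
\[
\Tr(\dot Q_s^\psi K)=\sum_a\omega(a)Y^\psi(a,ga)K(a,ga).
\]
On the support of $\omega$, the point $o$ is near $[a,ga]$. So $Y^\psi(a,ga)=Y^\psi(a,o)+O(\theta_2^{|a|})$, and the error contributes a holomorphic function of $\tau$. By (\ref{eq:diff}) and (\ref{eq:additive}), the function $\Phi_\tau(a)=\omega(a)K(a,ga)/H(a)$ belongs to $\cL$. At $\tau=0$ it is non-negative, and bounded below on the infinite set $\cD$. So it is positive at some point of $\partial V$, and its $\nu$-integral is positive.

Suppose instead that $\sC$ is finite, so that $Z\backslash V$ is finite. We have
\[
-\partial_s\Tr(\dot Q_s^\psi K)=\Tr(\dot Q_s^1K\dot Q_s^\psi K)-\Tr\bigl((\partial_s\dot Q_s^\psi)K\bigr).
\]
The second term is holomorphic in $\tau$, by (\ref{eq:Qbound}) and the argument used for $Y^\psi$. The first term is
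\[
\sum_{x\in Z\backslash V}\sum_aY^1(x,a)K(x,a)\,Y^\psi(a,gx)K(a,gx).
\]
We again replace $Y^\psi(a,gx)$ by $Y^\psi(a,o)$, and take
\[
\Phi_\tau(a)=\sum_{x\in Z\backslash V}Y^1(x,a)K(x,a)K(a,gx)/H(a).
\]
This belongs to $\cL$ and is bounded below at $\tau=0$. In both cases, (\ref{eq:claim}) follows from Lemma \ref{lem:trace}.

By Proposition \ref{prop:sum} and Theorem \ref{th:puiseux}, the series in (\ref{eq:claim}) is a holomorphic function of $\tau$ divided by $s'(\tau)$. Thus $F(s)=A(\sqrt{s-h})/\sqrt{s-h}$, where
\[
A(0)=\left.\frac{\nu(\Phi_\tau)\,\alpha(Y^\psi)}{2\sqrt{s_2}}\right|_{\tau=0}>0.
\]
Put $j=0$ if $\sC$ is infinite and $j=1$ if it is finite. Delange's theorem gives
\[
\sum_{\substack{\gamma\in\cP(\sC)\\ \ell(\gamma)\le T}}\ell(\gamma)^j\Bigl(\int_\gamma\psi\Bigr)e^{\int_\gamma\varphi}\sim\frac{A(0)}{h\sqrt\pi}\,\frac{e^{hT}}{T^{1/2}}.
\]
Dividing the summands by $\ell(\gamma)^{j+1}$ changes the power of $T$ to $3/2+j=\kappa$, by partial summation. The ratio of the constant for $\psi$ to the constant for $1$ is $\alpha(Y^\psi)/\alpha(Y^1)$, which is independent of $\sC$.

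So the normalized weighted orbital measures converge on positive H\"older functions, to a limit which does not depend on $\sC$. They therefore converge weak$^*$ to an invariant probability measure $m_\varphi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:livsic}]
Theorem 1.1 of \cite{PS} states that if $\wtX^t$ is transitive and $\int_\gamma f=0$ for all $\gamma\in\cP_0$, then $f=\omega(X)+L_Xu$. So suppose, for a contradiction, that some $\gamma\in\cP_0$ has $\int_\gamma f\ne0$.

By hypothesis, another orbit in $\cP_0$ has $\int_\gamma f=0$. Each closed orbit of $\wtX^t$ has a multiple which is coded by a closed path. Hence the vectors $(S^\circ_1(\beta),S^\circ_f(\beta))$, for closed paths $\beta$, span $\R^2$. It follows that, for all but countably many $\xi\in\R$, Lemma \ref{lem:line} applies to $\chi=\xi f-t$ for every $t\in\R$.

For these $\xi$, the series $D^{\pm\xi f}$ (with $\varphi=0$, $\psi=1$ and $\sC$ trivial) are holomorphic on the whole line $\mathrm{Re}\,s=h$. Delange's theorem then gives the same asymptotic for the non-negative weights $1+\cos(\xi\int_\gamma f)$ as for the weight $1$. So the average of $\cos(\xi\int_\gamma f)$ over $\{\gamma\in\cP_0:\ell(\gamma)\le T\}$ tends to zero.

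Integrate against a Gaussian density in $\xi$. By dominated convergence, the average of $\exp(-\frac12(\int_\gamma f)^2)$ tends to zero. This contradicts the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:walk}]
Take the Cayley graph of the support of $\mu$. Put $U_\varphi=\log\mu$ and $U_1=1$ on edges, and set both equal to zero on longer paths. Then $K_s$ is the Green function at $r=e^{-s}$, and it is symmetric. The flow entered sections \ref{sec:green}--\ref{sec:singularity} only through the graph, the interactions and Lemma \ref{lem:symmetry}. So Theorem \ref{th:puiseux} applies, and the Green function is holomorphic in $\sqrt{\varrho-r}$ near $\varrho$. By (\ref{eq:tripod}), $df(o,o)/d\tau<0$ at $\tau=0$, so the coefficient of $\sqrt{\varrho-r}$ is negative.

By aperiodicity, the first statement of Lemma \ref{lem:line} applies with $U_\chi=-tU_1$ for each $t\notin2\pi\Z$. Hence $\varrho$ is the only singularity on the circle of convergence. The expansion, with $a_0>0$, now follows from Darboux's method \cite{FO}.
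\end{proof}

\begin{remark}
We do not know whether Theorem \ref{th:main} holds when the flow is not reversible and $G$ is not virtually free. The two alternative hypotheses are used only to prove Lemma \ref{lem:barrier}. Theorems \ref{th:main} and \ref{th:livsic} therefore hold for any non-elementary hyperbolic cover with a mixing lifted flow for which that estimate can be established.
\end{remark}

\end{document}
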